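\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=false]{hyperref}
\newcommand{\op}{\operatorname}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ad}{\op{ad}}
\newcommand{\Ver}{\op{Ver}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Hecke eigenvalues modulo $p$ on a curve of characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective curve of genus $g\ge2$ over a finite field of odd characteristic $p$. We determine which systems of Hecke eigenvalues modulo $p$ come from everywhere unramified cusp forms for $\mathrm{PGL}_2$ on $X$. This is an analogue of Serre's modularity conjecture in the characteristic of the curve. A system is modular exactly when it is the norm of a Hasse invariant of positive degree for which a certain linear equation, involving the Cartier operator, has a nonzero solution. The criterion holds for every system taking a value other than $0,\pm1$, and for every nonzero system if $p>4g-3$. To prove it, we express the number of cusp forms with a given reduction as an intersection number on a Verschiebung-fixed locus, and show that this number is positive.
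\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Results of this paper}

\subsubsection{} Let $p$ be an odd prime, $q=p^f$, and $k=\overline{\mathbb F}_p$. Throughout, $X$ is a geometrically connected smooth projective curve over $\mathbb F_q$ of genus $g\ge2$. A \emph{cusp form} will mean an everywhere unramified cuspidal automorphic representation of $\mathrm{PGL}_2$ over the function field of $X$, with coefficients in $\Qb$. For a closed point $x$, the Hecke operator $T_x$ sums over the subsheaves of colength one at $x$ in a rank two bundle. Its eigenvalues on cusp forms are algebraic integers, so they can be reduced to $k$.

A \emph{system} is a family $a=(a_x)$ of elements of $k$ indexed by the closed points of $X$. Let $\op{mult}(a)$ be the number of cusp forms whose eigenvalues reduce to $a$. We call $a$ \emph{modular} if $\op{mult}(a)>0$. The problem is to say which systems are modular.

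\subsubsection{} Modulo a prime $\ell\ne p$, the corresponding problem is about Galois representations, and it was treated by de Jong \cite{dJ} and B\"ockle--Khare \cite{BK}. At $\ell=p$ the parameter of a cusp form is an $F$-isocrystal. Its Frobenius is not invertible modulo $p$, so there is no two-dimensional residual representation.

In rank one, Zhao \cite{Zh} describes $p$-torsion class field theory through the fixed locus of the Verschiebung on the moduli space of line bundles with connection. He suggests that mod $p$ automorphic objects of higher rank might also be reached from the Langlands dual side. We carry this out in rank two, at the level of Hecke eigenvalues.

\subsubsection{}\label{sec-hasse} Put $Y=X\otimes_{\mathbb F_p}k$, a disjoint union of $f$ curves, and let $F=\op{Fr}_X\otimes\op{id}_k$, where $\op{Fr}_X$ is the $p$th power map. The Cartier operator $\mathrm C:F_*\Omega\to\Omega$ is $\cO_Y$-linear. For a line bundle $N$, it therefore sends rational sections of $\Omega\otimes F^*N$ to rational sections of $\Omega\otimes N$.

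A \emph{Hasse pair} is a line bundle $L$ on $Y$ with an injective map $H:L\to F^*L$. The points of $Y$ above $x$ form one orbit of $F$. Composing the maps $H(y):L_y\to L_{F(y)}$ around the orbit gives a scalar
$$a_x(L,H)=\prod_{y\mapsto x}H(y)\in k.$$
Let $\Theta(L,H)$ be the $k$-vector space of sections $\theta\in \mathrm H^0(Y,\Omega\otimes L^{-2})$ such that
\begin{equation}\label{eq-theta}
\mathrm C(\theta/H^2)=\theta,\qquad \op{ord}_y\theta\ge\op{ord}_yH-1\quad\text{for all }y\in Y(k).
\end{equation}
Call a system \emph{exceptional} if all its values lie in $\{0,1,-1\}$.

\begin{thmA}
Suppose that $a$ is not exceptional, or that $a\neq0$ and $p>4g-3$. The following are equivalent:
\begin{enumerate}[(a)]
\item $a$ is modular;
\item $a=a(L,H)$ for a Hasse pair with $\deg L>0$ and $\Theta(L,H)\ne0$.
\end{enumerate}
\end{thmA}

\subsubsection{} Condition (b) can be checked by hand. Take $q=3$ and the curve $s^2=t^5-t$. Choose $c,\mu\in k$ with $c^4=-1$ and $\mu^2=-c$. Let $L=\cO(\infty)$, $H=\mu(t-c)$ and $\theta=dt/s$. The zeros of $H$ are simple, and
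$$\mathrm C(\theta/H^2)=\frac{\mathrm C\big((t-c)(t^5-t)\,dt\big)}{\mu^2s\,(t-c^3)}=\frac{(-ct-1)\,dt}{\mu^2s\,(t-c^3)}=\theta.$$
The value $-\mu c$ at the origin is not $0$ or $\pm1$. Hence there is a cusp form with $T_x\equiv\prod_{y\mapsto x}\mu(t(y)-c)$ for all $x\ne\infty$.

\subsubsection{} Here is the plan of the proof. Let $M$ be the moduli space of stable $\mathrm{SL}_2$-connections $E$ on a lift of $X$. Frobenius pullback does not act on $M$ integrally. We replace $M$ by a space $V$ with the same generic fiber, which also records a map $\psi:E'\to E$ of determinant $p$. On $V$ there is a Verschiebung with values in $M$. By Abe's theorem \cite{Abe}, its fixed points in characteristic zero are the cusp forms with nonzero reduction. Its fixed points modulo $p$ are governed by \eqref{eq-theta}.

The special fiber of $V$ is covered by smooth spaces $V_d$, indexed by the degree of $L$. The fixed points in $V_d$ with system $a$ form a proper space, which carries an intersection number $I_d(a)$.

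\begin{thmB}
For every nonzero system $a$, we have $\op{mult}(a)=\sum_dI_d(a)$.
\end{thmB}

Nothing forces the fixed locus to be finite, so the sign of $I_d(a)$ is unclear at this stage. The main step is to show that $I_d(a)\ge0$ for all $d$, with strict inequality when $d$ is minimal. We allow poles at auxiliary points where $a_x\ne0,\pm1$. This gives a second set of equations for the fixed locus. Some of them cut out a space of the expected dimension. The others take values in a sum of copies of a line bundle which is generated by the coefficients of $\theta$.

\subsubsection{} For nowhere vanishing $\theta$, equation \eqref{eq-theta} goes back to Ihara \cite{Ih} and to Mochizuki's nilpotent indigenous bundles \cite{Mo}. The dictionary between the two is due to Bouw--Wewers \cite{BW}, and Lemma \ref{lem-rebuild} is a variant of it. The closest lifting theorems are those of Mochizuki \cite{Mo}, Lan--Sheng--Yang--Zuo \cite{LSYZ} and Krishnamoorthy--Yang--Zuo \cite{KYZ}. They rest on an ordinarity or genericity hypothesis. Theorem A has no such hypothesis and allows $\theta$ to have zeros; in exchange, the lift may have ramified coefficients.

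Counting cusp forms as fixed points of the Verschiebung on the generic fiber was proposed by Deligne \cite{De}; see Abe--Yu \cite{AY}. Our integral model borrows $\psi$ from the Drinfeld--Lafforgue--Vinberg degeneration \cite{Sc}, and its Verschiebung is a case of the lifted inverse Cartier transform \cite{OV,Sh,Xu}. The idea of deducing a lift from the size of the special fiber is that of \cite{dJ}. In place of finiteness we use properness, Siebert's formula \cite{Si}, and an easy case of Fulton--Lazarsfeld positivity \cite{FL}.

\subsubsection{} We do not treat $p=2$, the zero system, or higher rank, and we do not construct automorphic sheaves. For a nonzero exceptional system with $p\le4g-3$, we prove Theorem B and ``(a) $\Rightarrow$ (b)'', but not the converse.

\subsection{Organization}

\subsubsection{} Section 1 constructs $V$ and its Verschiebung. Section 2 describes the fixed locus in both characteristics and proves Theorem B. Section 3 proves the positivity of the intersection numbers, and with it Theorem A.

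\subsection{Notations}

\subsubsection{} Fix a smooth projective lift $\cX$ of $X$ to $W(\mathbb F_q)$ and view it as a curve over $\mathbb Z_p$. Write $\cX_R=\cX\otimes_{\mathbb Z_p}R$, so that $\cX_k=Y$. Number the components of $Y$ by $\mathbb Z/f$ so that $F(Y_i)=Y_{i+1}$. A line bundle on $Y$ has a degree $d=(d_i)$. We write $d>0$ if all $d_i>0$, and $|d|=\sum d_i$. Put $\gamma=f(g-1)$.

A map of bundles on $\cX_R$ is \emph{nondegenerate} if it is nonzero on each component of each geometric fiber. In families, $\mathrm H^0$ and $R\Gamma$ denote direct images to the base.

\subsubsection{} An $\mathrm{SL}_2$-bundle is a rank two bundle with a symplectic form $\langle\,,\rangle$. Connections and isomorphisms preserve the form. For any linear map $\psi$ between two such bundles, $\psi^\dagger$ is its adjoint, so that $\psi^\dagger\psi$ and $\psi\psi^\dagger$ are multiplication by $\det\psi$.

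When the automorphisms in a moduli stack form a fixed finite group of signs, we pass to the algebraic space over which the stack is a gerbe. Sheaves on which the signs act trivially descend to it. We use Chapters 1--6 of \cite{Fu}, which apply to algebraic spaces \cite[\S6.1]{EG}.

\section{The Verschiebung in rank two}

This section constructs the space $V$, computes the cycle of its special fiber, and defines the Verschiebung on it.

\subsection{Connections with a modification}

\subsubsection{} An $\mathrm{SL}_2$-connection is \emph{stable} if on each geometric component every horizontal line subbundle has negative degree. Stable connections on $\cX$ have a quasi-projective moduli scheme $M$ over $\mathbb Z_p$, by \cite[Theorem 1.1]{La} and Weil restriction. As $p$ is odd, $\mathrm H^0_{\dR}(\ad E)$ vanishes, and so does its dual $\mathrm H^2_{\dR}(\ad E)$. Thus $M$ is smooth of relative dimension $r=6\gamma$, with tangent spaces $\mathrm H^1_{\dR}(\ad E)$.

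\subsubsection{} Consider a point $(E,\nabla)$ of $M$, an $\mathrm{SL}_2$-bundle $E'$, and a map $\psi:E'\to E$ with $\det\psi=p$. The operator
$$\nabla'=\psi^\dagger\circ\nabla\circ\psi$$
is a $p$-connection on $E'$. In characteristic $p$ it is a Higgs field of square zero. Let $V$ classify these data, subject to the open condition that $\nabla'$ is a nondegenerate stable Higgs field at points of characteristic $p$. The projection $\op{pr}:V\to M$ is an isomorphism after inverting $p$.

\subsubsection{}\label{sec-factor} In characteristic $p$, suppose that $\psi$ factors through a line bundle:
$$\psi:E'\xrightarrow{\ v\ }L\xrightarrow{\ u\ }E.$$
Over a field one can always take $L=\op{im}\psi$. Define $w:L^{-1}\to E'$ by $v=\langle w,-\rangle$. Then $\psi^\dagger=\langle-,u\rangle w$, and so
\begin{equation}\label{eq-higgs}
\nabla'=\theta\cdot wv,\qquad\theta:=\langle\nabla u,u\rangle\in \mathrm H^0(\Omega\otimes L^{-2}).
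\end{equation}
The open condition says that $\theta$ and $v$ are nondegenerate and $\deg\op{im}v>0$.

It follows that $0<\deg L|_{Y_i}\le g-1$, so $V$ is of finite type. Also $\op{Hom}(\op{im}v,\ker v)=0$, so $E'$ has no automorphisms fixing $v$, even infinitesimally. The only automorphisms of a point of $V$ are therefore the signs $(\pm1)^f$.

\subsection{The special fiber}

\subsubsection{} Let $B_d$ be the $k$-stack of triples $(L,E',v)$ with $\deg L=d$, $v$ nondegenerate and $\deg\op{im}v>0$. The map $\ad E'\to E'\otimes L$, $\xi\mapsto\xi w$, is generically surjective, hence surjective on $\mathrm H^1$. So $B_d$ is smooth over the Picard stack, and
$$\dim B_d=\chi(E'\otimes L)-\chi(\ad E')-\chi(\cO)=2|d|+2\gamma.$$

Let $V_d$ classify a point of $M_k\times B_d$ together with $u:L\to E$ such that $\theta$ is nondegenerate. Setting $\psi=uv$ gives $\pi_d:V_d\to V_k$. This map is proper, since $V_d$ is the closed locus, in the relative Quot space of subsheaves $L\subset E$, through which $\psi$ factors. The images of the $\pi_d$ cover $V_k$.

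Let $V^\circ\subset V$ and $V_d^\circ\subset V_d$ be the open loci where $\psi$ vanishes at no point of the curve. There $\op{im}\psi$ is a subbundle in characteristic $p$, so $V_k^\circ=\bigsqcup_dV_d^\circ$.

\begin{lem}\label{lem-smooth}
\begin{enumerate}[(a)]
\item $V_d$ is smooth of dimension $r$, and in $K$-theory
$$[T_{V_d}]=[T_M]+[T_{B_d}]+[R\Gamma(E\otimes L^{-1})].$$
\item $V^\circ$ is smooth over $\mathbb Z_p$.
\item $V_d^\circ$ is dense in $V_d$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that at a point of $V_d$:
\begin{equation}\label{eq-rigid}
\xi\in \mathrm H^0(\ad E),\quad(\nabla\xi)u=0\quad\Longrightarrow\quad\xi=0.
\end{equation}
The saturation of $u(L)$ has positive degree, so $\xi$ preserves it and acts on it by a locally constant scalar $c$. Then $0=(\nabla\xi)u=(c-\xi)\nabla u$. Since $u$ and $\nabla u$ span $E$ generically, $\xi=c$. As $\xi$ is traceless, it is zero.

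(a) The space $V_d$ is open in the space of sections of $E\otimes L^{-1}$ over the smooth stack $M_k\times B_d$. As $\chi(E\otimes L^{-1})=-\dim B_d$, it suffices to show that the obstruction map
$$\mathrm H^1_{\dR}(\ad E)\oplus \mathrm H^1(\cO)\to \mathrm H^1(E\otimes L^{-1})$$
is surjective. By duality, a functional on its cokernel is a map $\beta:E\to L\otimes\Omega$ such that $\beta u=0$ and $u\beta$ has zero class in $\mathrm H^1_{\dR}(\ad E)$. Thus $u\beta=\nabla\xi$ for some $\xi$, and \eqref{eq-rigid} gives $\beta=0$.

(b) On $V^\circ$, the triple $(E',E,\psi)$ is locally isomorphic to $\op{diag}(1,p)$. It is thus a torsor under the stabilizer of this matrix in $\mathrm{SL}_2\times\mathrm{SL}_2$. That group scheme has equation $x_{11}x_{22}-px_{12}x_{21}=1$, so it is smooth. If $\mathfrak g$ is the associated bundle of Lie algebras, obstructions lie in $\mathrm H^2$ of the complex $\mathfrak g\to\ad E\otimes\Omega$. In characteristic $p$, $\mathfrak g$ maps onto the stabilizer $\mathfrak b\subset\ad E$ of $u(L)$. So this $\mathrm H^2$ is dual to $\{\xi\in \mathrm H^0(\ad E):\nabla\xi\in\mathfrak b^\perp\otimes\Omega\}$, which vanishes by \eqref{eq-rigid}.

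(c) For $d'>0$, let $M_{d'}\subset M_k$ be the locus where $E$ has a line subbundle $N$ of degree $d'$. Such a subbundle is unique. The fibers of $V_{d'}^\circ\to M_{d'}$ are the spaces $\mathrm H^1(N^{-2})$ of extensions $E'$, so $\dim M_{d'}\le r-2|d'|-\gamma$.

A point of $V_d$ where $u$ has $e$ zeros and $v$ has $e'$ zeros is given by a point of some $M_{d'}$ with $|d'|=|d|+e$, the two divisors, and the extension $E'$. This stratum has dimension at most
$$(r-2|d|-2e-\gamma)+e+e'+(2|d|-2e'+\gamma)=r-e-e'.\qedhere$$
\end{proof}

Let $V^\flat\subset V$ be the closure of the generic fiber. It contains $V^\circ$, and $V_k\setminus V^\circ_k$ has dimension less than $r$. We obtain:

\begin{cor}\label{cor-cycle}
The spaces $V_k^\flat$ and $V_k$ have the same support, each $\pi_d$ factors through $V^\flat_k$, and $[V_k^\flat]=\sum_d\pi_{d*}[V_d]$. \qed
\end{cor}

\subsection{Frobenius pullback}

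\subsubsection{}\label{sec-sharp} Cover the $p$-adic completion of $\cX$ by affine opens $U_\alpha$ with Frobenius lifts $\sigma_\alpha$, and put $\zeta_\alpha=d\sigma_\alpha/p$. Consider $(E,\nabla,E',\psi)$ with $\det\psi=p$ over a $p$-complete flat $\mathbb Z_p$-algebra. Taylor's formula glues the pullbacks $\sigma_\alpha^*E$ to a connection $F^*E$. It converges because $p$ is odd.

Embed $\sigma_\alpha^*E'$ in $F^*E$ by $\sigma_\alpha^*\psi$. The connection preserves it: if $\nabla'$ has matrix $A$ in a basis, the induced connection has matrix $\zeta_\alpha(\sigma_\alpha^*A)$. The gluing preserves it too. Indeed, let $z$ be a coordinate, $\partial=d/dz$, and $\sigma_\alpha(z)-\sigma_\beta(z)=ph$. Taylor's formula reads
$$\sigma_\alpha^*e\longmapsto\sigma_\beta^*e+\sum_{j\ge1}\frac{p^{j-1}}{j!}\,h^j\,\sigma_\beta^*(\psi^\dagger\nabla_\partial^j\psi e),\qquad e\in E'.$$
We obtain an $\mathrm{SL}_2$-connection $E^\sharp\subset F^*E$, independent of the cover and the lifts.

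\subsubsection{} For $j\ge2$, the number $p^{j-1}/j!$ is divisible by $p$. So modulo $p$, the bundle $E^\sharp$ is glued from copies of $F^*E'$ by $1+h_{\alpha\beta}(F^*\nabla')$, and its connection is $\nabla^{\mathrm{can}}+\zeta_\alpha(F^*\nabla')$. This is the inverse Cartier transform of \cite{OV}. Here $h_{\alpha\beta}:F^*\Omega\to\cO$ sends $F^*dz$ to $h$. For a local one-form $\omega$ we have
\begin{equation}\label{eq-zeta}
d\big(h_{\alpha\beta}(F^*\omega)\big)=(\zeta_\alpha-\zeta_\beta)(F^*\omega),\qquad\mathrm C\big(\zeta_\alpha(F^*\omega)\big)=\omega.
\end{equation}

Write $E(v,\theta)$ for this transform when the Higgs field is $\theta\cdot wv$. Since $vw=0$, the maps $F^*w:F^*L^{-1}\to E(v,\theta)$ and $F^*v:E(v,\theta)\to F^*L$ are well defined. Where $v$ is surjective, trivialize $L$ and choose $b\in E'$ with $v(b)=1$. For a section $u=G\,F^*w+H\,F^*b$ in the chart $\alpha$, we find
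\begin{equation}\label{eq-wronskian}
\langle\nabla u,u\rangle=H\,dG-G\,dH+H^2\zeta_\alpha(F^*\theta).
\end{equation}
If $H\ne0$, dividing by $H^2$ and using \eqref{eq-zeta} gives
\begin{equation}\label{eq-cartier}
\mathrm C\big(\langle\nabla u,u\rangle/H^2\big)=\theta.
\end{equation}

At a point of $V_k$, this shows that the only horizontal line subbundle of $E(v,\theta)$ is $\ker F^*v$. It has negative degree, so $E(v,\theta)$ is stable. Hence $E^\sharp$ defines a morphism of $p$-adic completions, the \emph{Verschiebung}
$$\Ver:\widehat V^\flat\to\widehat M.$$

\subsubsection{}\label{sec-Z} Let $Z$ classify a point of $\widehat V^\flat$ with an isomorphism of connections $\iota:E^\sharp\xrightarrow{\sim}E$. The signs $(\epsilon_i)$ act on $\iota$ through $(\epsilon_i\epsilon_{i+1})$. So $Z$ is an \'etale double cover of the fixed locus $(\op{pr},\Ver)^{-1}(\Delta)$, where $\Delta$ is the diagonal of $M$. The deck transformation negates $\iota$ on one component of the curve.

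On $Z$ there is a horizontal map of determinant $p$,
$$\varphi=\iota\circ F^*\psi^\dagger:F^*E\to E.$$
Let $a_x$ be the function on $Z_k$ given by the trace of $\varphi$ composed around the orbit above $x$.

Take a field-valued point of $Z_k$ and a factorization $\psi=uv$, and put $H=F^*v\circ u$. If $H$ vanished on a component, so would $\theta=\langle\nabla u,u\rangle$. Thus $(L,H)$ is a Hasse pair, and $\mathrm C(\theta/H^2)=\theta$ by \eqref{eq-cartier}. The formula for $\psi^\dagger$ in \S\ref{sec-factor} shows that $a_x=a_x(L,H)$, whichever factorization is chosen.

\section{Counting cusp forms by their reduction}

We now show that $Z_k$ splits into proper pieces indexed by systems, and that the points of $Z$ in characteristic zero are cusp forms. Comparing the two fibers gives Theorem B.

\subsection{Hasse pairs}

\begin{lem}\label{lem-hasse}
Let $(L,H)$ be a Hasse pair of degree $d$ with system $a$, and let $S$ be the finite set $\{x:a_x=0\}$.
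\begin{enumerate}[(a)]
\item Either $d=0$ and $S$ is empty, or $d>0$ and $S$ is nonempty.
\item The map $L\mapsto F^*L\otimes L^{-1}$ on $\op{Pic}^d(Y)$ has finite fibers. Up to isomorphism, only finitely many Hasse pairs have degree $d$ and system $a$.
\item There is a character $\chi:\pi_1(X\setminus S)\to k^\times$ of finite order with $\chi(\op{Frob}_x)=a_x$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The section $H$ has $pd_{i+1}-d_i\ge0$ zeros on $Y_i$. Going around the cycle gives $d_i\ge0$, and $d_i>0$ implies $d_{i+1}>0$. The total number of zeros is $(p-1)|d|$.

(b) As in \cite[\S2.1]{Zh}, the endomorphism $F^*-\op{id}$ of $\op{Pic}^0(Y)$ is dual to the Lang isogeny. This proves the first claim. The divisor of $H$ has fixed degree and lies over $S$. So there are finitely many choices for it, and then for $L$. These determine $H$ up to scalars $c_i$ on the components. Up to isomorphism only $\prod c_i$ matters, and a power of it is fixed by any nonzero $a_x$.

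(c) The pair is defined over a finite subfield $k_0\subset k$. Over $X\setminus S$ it is a vector bundle with an action of $k_0$ and an isomorphism to its Frobenius pullback. By Katz's equivalence \cite[Proposition 4.1.1]{Ka73}, this is a rank one $k_0$-local system.
\end{proof}

\subsubsection{} Given $(L,H,\theta)$, a \emph{completion} is a triple $(E',v,u)$, with $v:E'\to L$ surjective and $u:L\to E(v,\theta)$, such that $F^*v\circ u=H$ and $\langle\nabla u,u\rangle=\theta$.

\begin{lem}\label{lem-rebuild}
\begin{enumerate}[(a)]
\item Let $R$ be a $k$-algebra and $U\subset X$ an open subset. Suppose $(L,H,\theta)$ is given on $U\otimes_{\mathbb F_p}R$, with $H$ invertible and $\mathrm C(\theta/H^2)=\theta$. Then it has a completion, unique up to unique isomorphism.
\item For a Hasse pair on $Y$, a completion of $(L,H,\theta)$ exists if and only if $\theta\in\Theta(L,H)$. It is unique if all zeros of $H$ have order less than $p$.
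\end{enumerate}
\end{lem}
\begin{proof}
The ``only if'' in (b) follows from \eqref{eq-wronskian} and \eqref{eq-cartier}.

Let $D$ be the divisor of $H$. Let $\mathcal G$ be the direct image under $F$ of the sheaf of families $(g_\alpha)$, where $g_\alpha$ is a section of $F^*L^{-2}(D)$ on the chart $\alpha$ and
$$dg_\alpha=\theta/H^2-\zeta_\alpha(F^*\theta),\qquad g_\beta=g_\alpha+h_{\alpha\beta}(F^*\theta).$$
These conditions are compatible by \eqref{eq-zeta}. A local section $c$ of $L^{-2}$ acts on $\mathcal G$ by adding $F^*c$.

Given a completion, a local splitting of $v$ yields the section $G/H$ of $\mathcal G$, by \eqref{eq-wronskian}. Changing the splitting moves this section by the action of $L^{-2}$. Conversely, an $L^{-2}$-torsor inside $\mathcal G$ defines an extension $E'$ of $L$ by $L^{-1}$, and $u=H(g_\alpha F^*w+F^*b)$ makes it a completion. Thus completions correspond to global sections of $\mathcal G/L^{-2}$.

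Away from $D$, the sheaf $\mathcal G$ is an $L^{-2}$-torsor, by Cartier's exact sequence
$$0\to\cO\to F_*\cO\xrightarrow{d}F_*\Omega\xrightarrow{\mathrm C}\Omega\to0.$$
This proves (a). Now let $\theta\in\Theta(L,H)$, and consider a zero of $H$ of order $m$. The form $\theta/H^2-\zeta_\alpha(F^*\theta)$ is killed by $\mathrm C$ and has a pole of order at most $m+1$. So it has a rational primitive, whose polar terms of order greater than $m$ are horizontal and can be removed. Hence all stalks of $\mathcal G/L^{-2}$ are nonempty, and all but finitely many are points. Such a sheaf has a global section. If $m<p$, a horizontal section with a pole of order at most $m$ is regular, so that stalk is a point too.
\end{proof}

\subsection{The fixed locus modulo $p$}

\begin{prop}\label{prop-proper}
The values of the functions $a_x$ are constant on each connected component of $Z_k$. The union $Z_{a,k}$ of the components with system $a$ is proper over $k$. It is nonempty if and only if $a$ satisfies condition (b) of Theorem A.
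\end{prop}
\begin{proof}
A nonzero $\theta\in\Theta(L,H)$ is nondegenerate: by \eqref{eq-theta}, if it vanishes on $Y_i$, it vanishes on $Y_{i+1}$. The last assertion now follows from Lemma \ref{lem-rebuild}(b) and Corollary \ref{cor-cycle}, taking $L=\op{im}\psi$.

Let $K$ be the function field of a smooth complete curve over $k$, and $R$ one of its local rings. We freely replace $K$ by finite extensions. Take a $K$-point of $Z_k$, with $L=\op{im}\psi$. We may assume that $\theta$ has even order along each component of the special fiber of $\cX_R$. Then $L$ has a unique extension to $\cX_R$ for which $\theta$ is regular and nondegenerate.

Let $n_i$ be the order of $H$ along the component $Y_i$ of the special fiber. The operator $\mathrm C$ is $R$-linear, so it does not lower such orders. Hence $\mathrm C(\theta/H^2)=\theta$ gives $-2n_i\le0$. Therefore $H$ is regular on $\cX_R$, and $a_x\in R$. As $R$ was arbitrary, $a_x\in k$. So $a_x$ is constant on every curve in $Z_k$, which proves the first assertion.

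Since $Z_{a,k}$ is of finite type over $k$, the valuative criterion may be checked on these rings $R$. Let $S=\{x:a_x=0\}$, a finite nonempty set. At every $k$-point of $Z_{a,k}$ the zeros of $H$ lie over $S$, so the same holds at our $K$-point. It also holds on the special fiber of $\cX_R$, because $a_x$ is a unit for $x\notin S$.

By Lemma \ref{lem-rebuild}(a), the triple $(E',v,u)$ extends uniquely from $\cX_K$ to its union with $(X\setminus S)\otimes R$. The complement is a finite set of closed points of a regular surface. So $E'$ extends uniquely to an $\mathrm{SL}_2$-bundle on $\cX_R$, and $v$ and $u$ extend with it. On the special fiber, $H$ and $\theta$ are nondegenerate. The Hasse pair carried by $\op{im}\psi$ there has system $a$, so it has positive degree by Lemma \ref{lem-hasse}(a). We have found an $R$-point of $Z_{a,k}$.

For uniqueness, take any $R$-point extending the given $K$-point. Its $\psi$ factors through the double dual of its image, a line bundle for which $\theta$ is nondegenerate. This must be the extension of $L$ chosen above, and that extension determined everything else.
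\end{proof}

\subsubsection{} Let $Z_a$ be the open and closed formal subspace with special fiber $Z_{a,k}$. It is defined over $W(k_0)$ for some finite field $k_0\subset k$.

The deck transformation of \S\ref{sec-Z} multiplies $a_x$ by $(-1)^{\deg x}$, the degree being taken over $\mathbb F_q$. There are infinitely many points of odd degree, and $a_x\ne0$ for almost all $x$ if $Z_a$ is nonempty. So $Z_a$ is disjoint from its translate. It is thus an open and closed subspace of $(\op{pr},\Ver)^{-1}(\Delta)$.

Put $Z_{a,d}=\pi_d^{-1}(Z_{a,k})$, which is proper. The refined intersection $\Delta^![V_d]$, taken along $(\op{pr},\Ver):V_d\to M_k\times M_k$, is a zero-cycle class on the fixed locus in $V_d$. We define $I_d(a)$ as the degree of its part supported on $Z_{a,d}$.

\subsection{The fixed locus in characteristic zero}

\subsubsection{} We need four facts about convergent $F$-isocrystals on $X$ with coefficients in $\Qb$.
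\begin{enumerate}[(i)]
\item Cusp forms correspond bijectively to isomorphism classes of irreducible $F$-isocrystals $\cE$ of rank two with determinant $\Qb(-1)$. The eigenvalue of $T_x$ is the trace of Frobenius at $x$. This is \cite[Theorem 4.2.2]{Abe}, after a half Tate twist.
\item The Newton polygon can only rise under specialization, with fixed endpoints. On an open set where it is constant, there is a slope filtration starting with the smallest slope \cite[Corollaries 2.3.2 and 2.6.3]{Ka79}.
\item Restriction to a dense open subset is fully faithful (Kedlaya; see \cite[Theorem 2.2.3]{DK}).
\item For $\cE$ as in (i), $\ad\cE$ is pure of weight zero \cite{Dr}. Hence $\mathrm H^1_{\mathrm{rig}}(X,\ad\cE)$ is pure of weight one, by \cite{Ke} and duality.
\end{enumerate}
In the situation of (i), the slopes at $x$ are $0$ and $1$ if $a_x\ne0$. Otherwise both lie strictly between $0$ and $1$.

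\begin{prop}\label{prop-points}
Let $a\ne0$. The points of $Z_a$ with values in $\overline{\mathbb Z}_p$, over $W(k_0)$, correspond bijectively to cusp forms with reduction $a$.
\end{prop}
\begin{proof}
A point gives an $F$-isocrystal $(E[1/p],\nabla,\varphi)$ with determinant $\Qb(-1)$, whose traces reduce to $a$. Some $a_x$ vanish and some do not, so its Newton polygon is not constant. Objects of rank one have constant slope, so it is irreducible. By (i) it defines a cusp form.

Suppose two points give isomorphic $F$-isocrystals. Scale the isomorphism to have determinant one. It identifies the two lattices $E$, since $M$ is separated. It also identifies the sublattices $\psi(E')$, because their pullbacks under the faithfully flat maps $\sigma_\alpha$ equal $p\varphi^{-1}(E)$. Thus the points agree.

It remains to construct a point from a given $\cE$ with reduction $a$. Let $\mathfrak o\supset W(\mathbb F_q)$ be the ring of integers of a field of coefficients, with uniformizer $\varpi$. By (ii), $\cE$ has a subobject of rank one and slope zero on some affine open $U$. Let $\Lambda$ be the ring of functions on the formal lift of $U$, tensored over $\mathbb Z_p$ with $\mathfrak o$, and let $\sigma$ be a Frobenius lift. After shrinking $U$, there is a basis with $\langle e_0,e_1\rangle=1$ and
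\begin{align*}
\varphi(e_0)&=\alpha e_0,&\varphi(e_1)&=p(\alpha^{-1}e_1+\beta e_0),\\
\nabla e_0&=\eta e_0,&\nabla e_1&=-\eta e_1+\omega e_0.
\end{align*}
Since the slope is zero, the orders of $\alpha$ on the $f$ components sum to zero. After rescaling the basis on each component, we may assume $\alpha\in\Lambda^\times$. Horizontality of $\varphi$ means
$$\eta=\sigma^*\eta-d\alpha/\alpha,\qquad\alpha^{-1}\omega+d\beta+\beta(\eta+\sigma^*\eta)=\alpha\,p^{-1}\sigma^*\omega.$$
As $\sigma^*$ is divisible by $p$ on forms, $\eta$ is integral and $\eta\equiv-d\alpha/\alpha$ modulo $p$. Choose $j$ so that $\beta_0=\varpi^{-j}\beta$ and $\omega_0=\varpi^{-j}\omega$ are integral. Then
\begin{equation}\label{eq-lattice}
\omega_0/\alpha^2+d(\beta_0/\alpha)\equiv p^{-1}\sigma^*\omega_0\pmod\varpi.
\end{equation}

Suppose $\omega_0\equiv0$. Then $\beta_0/\alpha\equiv\sigma(c)$ for some $c\in\Lambda$. Replacing $e_1$ by $e_1-p\varpi^jc\,e_0$ changes $\beta_0$ by $p\alpha^{-1}c-\alpha\sigma(c)$, and changes $\omega_0$ by a multiple of $p$. So $j$ can be increased by one. If this went on forever, $e_1$ would converge to a splitting of $\cE|_U$, contradicting (iii). We therefore reach $\omega_0\not\equiv0$. Applying $\mathrm C$ to \eqref{eq-lattice} shows that $\omega_0\not\equiv0$ on every component. Enlarge $\mathfrak o$ and replace the basis by $(\varpi^{j/2}e_0,\varpi^{-j/2}e_1)$, so that $j=0$.

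Over $U$, let $E$ have basis $(e_0,e_1)$, let $E'$ have symplectic basis $(pe_0,e_1)$, and let $\psi$ be the inclusion. By GAGA, $\cE$ is an algebraic connection on the generic fiber of the regular surface $\cX_{\mathfrak o}$. We have specified lattices at the generic points of the special fiber, so reflexive extension gives bundles $E'$ and $E$ on $\cX_{\mathfrak o}$. The connection preserves $E$, and $\iota=\varphi/p:E^\sharp\to E$ is an isomorphism, since both statements hold in codimension one.

On the special fiber, put $L=\op{im}\psi$. Over $U$ we have $H=\alpha$ and $\theta=\omega$, so both are nondegenerate, and $a(L,H)=a$. If no $a_x$ vanished, $\cE$ would be reducible by (ii). Hence $\deg L>0$ by Lemma \ref{lem-hasse}(a). The special fiber $E(v,\theta)$ of $E$ is then stable, and we have a point of $Z_a$.
\end{proof}

\subsection{Proof of Theorem B}

\subsubsection{} On rigid generic fibers, $\op{pr}$ is \'etale and $\Ver$ sends $E$ to $F^*E$. At a fixed point, the derivative of $\Ver$ is therefore the Frobenius of $\mathrm H^1_{\mathrm{rig}}(X,\ad\cE)$. By (iv), it does not have $1$ as an eigenvalue. So $(\op{pr},\Ver)$ is transverse to $\Delta$ on the generic fiber. By Proposition \ref{prop-points}, the quotient of $\cO_{Z_a}$ by its $p$-power torsion is finite flat of degree $\op{mult}(a)$ over $W(k_0)$.

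Let $\mathcal K$ be the summand supported on $Z_a$ of the derived pullback of $\cO_\Delta$ to $\widehat V^\flat$. It has finitely many cohomology sheaves, all coherent on $Z_a$. The one in degree zero is $\cO_{Z_a}$. By transversality, the others are killed by a power of $p$.

Since $Z_{a,k}$ is proper, $\chi(\mathcal F\otimes^{\mathbf L}_{W(k_0)}k)$ is defined for each coherent sheaf $\mathcal F$ on $Z_a$. It is additive in $\mathcal F$, and it vanishes if $\mathcal F$ is killed by a power of $p$. Hence
$$\chi(\mathcal K\otimes^{\mathbf L}_{W(k_0)}k)=\op{mult}(a).$$

\subsubsection{} By flatness, $\mathcal K\otimes^{\mathbf L}k$ is the corresponding summand of the derived pullback of $\cO_\Delta$ to $V_k^\flat$. Let $N=\op{pr}^*T_M$ on $Z_{a,k}$. Let $\overline C\subset\mathbb P(N\oplus\cO)$ be the projective closure of the normal cone of $Z_{a,k}$ in $V^\flat_k$, and let $Q$ be the universal quotient bundle. Deformation to the normal cone and the Koszul resolution of the zero section give
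$$\chi(\mathcal K\otimes^{\mathbf L}k)=\sum_i(-1)^i\chi\big(\overline C,{\textstyle\bigwedge^i}Q^\vee\big).$$
Both $\dim\overline C$ and the rank of $Q$ equal $r$. By Riemann--Roch, the sum is $\deg(c_r(Q)\cap[\overline C])$. This is the degree of $\Delta^![V_k^\flat]$ on $Z_{a,k}$. Since $\Delta^!$ commutes with proper pushforward, Corollary \ref{cor-cycle} identifies it with $\sum_dI_d(a)$. \qed

\section{Criterion of modularity}

In this section we determine the signs of the numbers $I_d(a)$ and deduce Theorem A.

\subsection{Main result}

\subsubsection{} The following statement contains Theorem A.

\begin{thm}\label{thm-main}
Let $a$ be a nonzero system, and consider the conditions:
\begin{enumerate}[(a)]
\item $a$ is modular;
\item $a=a(L,H)$ for a Hasse pair with $\deg L>0$ and $\Theta(L,H)\ne0$.
\end{enumerate}
Then (a) implies (b). The converse holds if $a$ is not exceptional, or if $p>4g-3$.
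\end{thm}

\subsection{Reduction}

\subsubsection{} Propositions \ref{prop-points} and \ref{prop-proper} give ``(a) $\Rightarrow$ (b)''. The next lemma reduces the converse to systems that are not exceptional.

\begin{lem}
If an exceptional system satisfies (b), then $p\le4g-3$.
\end{lem}
\begin{proof}
By Chebotarev's theorem, the character of Lemma \ref{lem-hasse}(c) has trivial square. So $L^2$ has a nondegenerate rational section $s$ with $F^*s=H^2s$. Put $e_y=\op{ord}_ys$ and $m_y=\op{ord}_yH$, so that $pe_{F(y)}=e_y+2m_y$. Going around an orbit shows that $e_y\ge0$, with strict inequality on each orbit containing a zero of $H$.

For nonzero $\theta\in\Theta(L,H)$, the one-form $\theta s$ is regular and nondegenerate. At a zero $y$ of $H$, its order is at least
$$m_y-1+e_y=\tfrac12(pe_{F(y)}+e_y)-1\ge\tfrac12(p-1).$$
This cannot exceed $2g-2$.
\end{proof}

\subsubsection{} Assume from now on that $a$ satisfies (b) and is not exceptional. Call a pair as in (b) \emph{minimal} if $|\deg L|$ is as small as possible. By Theorem B, it suffices to prove:

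\begin{prop}\label{prop-positive}
We have $I_d(a)\ge0$ for every $d$. If $d$ is the degree of a minimal pair, then $I_d(a)>0$.
\end{prop}

\subsection{Proof of Proposition \ref{prop-positive}}

\subsubsection{}\label{sec-lambda} We first find a positive line bundle. Let $T$ be a connected component of $Z_{a,d}$, with its reduced structure. By Lemma \ref{lem-hasse}(b), the class of $L$ and the divisor of $H$ are constant on $T$. So the universal $L$ is $L_0\boxtimes\nu_i$ on $Y_i\times T$, and $H$ identifies $\nu_i$ with $\nu_{i+1}$. We may thus write
\begin{equation}\label{eq-nu}
L=L_0\boxtimes\nu,\qquad F^*L=F^*L_0\boxtimes\nu.
\end{equation}
Here $\nu$ lives on the gerbe over $T$, and $\lambda=\nu^{-2}$ descends to $T$. The section $\theta$ defines a morphism
$$j:T\to\mathbb P\,\mathrm H^0(Y,\Omega\otimes L_0^{-2}),\qquad j^*\cO(1)=\lambda.$$

\begin{lem}\label{lem-minimal}
If $d$ is the degree of a minimal pair, then $Z_{a,d}$ is nonempty and $j$ is finite on each $T$.
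\end{lem}
\begin{proof}
Nonemptiness follows from Lemma \ref{lem-rebuild}(b). At any point of $Z_{a,d}$, the Hasse pair on $\op{im}\psi$ satisfies (b). By minimality, $v$ is surjective and $(L,H)$ is itself minimal.

Suppose $H$ vanishes to order at least $p$ at $y$. Let $s$ be the canonical section of $\cO(F(y))$, so that $F^*s$ has divisor $py$. Then $(L(-F(y)),\,Hs/F^*s)$ is a Hasse pair. It is isomorphic to $(L,H)$ off the orbit of $y$, and its Hasse map vanishes at $F(y)$. So it has system $a$, and hence positive degree. The section $\theta s^2$ satisfies \eqref{eq-theta} for it, contradicting minimality.

By Lemma \ref{lem-rebuild}(b), a point of $T$ is therefore determined by $(L,H,\theta)$. Scalar automorphisms of $(L,H)$ rescale $\theta$ arbitrarily. So $j$ has finite fibers, and it is proper.
\end{proof}

\subsubsection{} We now write different equations for $Z_{a,d}$. By Lemma \ref{lem-hasse}(c) and Chebotarev's theorem, infinitely many $x$ have $a_x\ne0,\pm1$. Choose finitely many of them, of total degree greater than $2g-2$. Let $\Sigma\subset Y$ be their preimage, a reduced $F$-stable divisor with $l$ points.

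Choose the cover in \S\ref{sec-sharp} so that only one chart $U_0$ meets $\Sigma$, and so that $\sigma_0(z)=z^p$ for a coordinate $z$ cutting out $\Sigma$. Then $\zeta_0(F^*(dz/z))=dz/z$. Hence $E(v,\theta)$ is still defined when $\theta$ has simple poles along $\Sigma$, and its connection then has simple poles along $\Sigma$.

Since $2d_i\le2g-2$, the spaces
$$P=\mathrm H^0(\Omega(\Sigma)\otimes L^{-2})$$
form a vector bundle. Fix $n\gg0$. Let $\cA$ classify the following data:
\begin{enumerate}[(i)]
\item a point $(L,E',v)$ of $B_d$ with $v$ surjective along $\Sigma$;
\item a nondegenerate $\theta\in P$;
\item a section $u\in \mathrm H^0(E\otimes L^{-1}(n\Sigma))$, where $E=E(v,\theta)$, such that $H=F^*v\circ u$ is nondegenerate.
\end{enumerate}
The only automorphisms are $\pm1$. The space $\cA$ is open in a tower of two vector bundles over $B_d$. It is therefore smooth, of dimension $\op{rk}P+2nl$.

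Only finitely many line bundles $L$ occur on $Z_{a,d}$. Over an affine open subset of $\op{Pic}^d(Y)$ containing them, choose a linear retraction
$$\rho:\mathrm H^0\big(\Omega((2n+1)\Sigma)\otimes L^{-2}\big)\to P$$
respecting the components of $Y$. Replace $\cA$ by the preimage of this open subset.

\subsubsection{} Let $Q=\mathrm H^0(E\otimes L^{-1}(n\Sigma)|_{n\Sigma})$ be the bundle of polar parts. The maps $F^*w$ and $F^*v$ give an exact sequence $0\to Q'\to Q\to Q''\to0$, where
$$Q'=\mathrm H^0\big(F^*L^{-1}\otimes L^{-1}(n\Sigma)|_{n\Sigma}\big),\qquad Q''=\mathrm H^0\big(F^*L\otimes L^{-1}(n\Sigma)|_{n\Sigma}\big).$$
Both have rank $nl$. Define a section of $Q\oplus P$ on $\cA$ by
$$\mathsf s=\big(\text{polar part of }u,\ \ \rho\langle\nabla u,u\rangle-\theta\big).$$

\begin{lem}\label{lem-second}
The space $Z_{a,d}$ is open in the zero scheme of $\mathsf s$. After removing the rest of that zero scheme from $\cA$, the localized top Chern class of $\mathsf s$ has degree $I_d(a)$.
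\end{lem}
\begin{proof}
On the zero scheme, $u$ is regular. So $\langle\nabla u,u\rangle$ lies in $P$, and it equals $\theta$. Taking residues at $y\in\Sigma$ in \eqref{eq-wronskian} gives
$$\op{res}_y\theta=H(y)^2\op{res}_{F(y)}\theta.$$
Going around the orbit above $x$, we get $(1-a_x(L,H)^2)\op{res}_y\theta=0$. Hence $\theta$ is regular on the open subspace where these factors are all invertible. On that subspace, our equations are exactly those defining $\pi_d^{-1}(Z_k)$. It contains $Z_{a,d}$ as an open subspace, by the choice of $\Sigma$.

We now have two embeddings of $Z_{a,d}$ in smooth spaces, namely $V_d$ and $\cA$. In each case it is the pullback of a regular embedding, with normal bundle $T_M$ and $Q\oplus P$ respectively. For a smooth ambient space $W$ and normal bundle $N$, the intersection class is the zero-dimensional part of
$$c(N)\cap s(Z_{a,d},W)=c(T_W-N)^{-1}\cap\big(c(T_W)\cap s(Z_{a,d},W)\big).$$
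The class in parentheses does not depend on $W$ \cite[Proposition 6.1 and Example 4.2.6]{Fu}. This is Siebert's formula \cite{Si}. It thus suffices to compare the classes $[T_W]-[N]$ on $Z_{a,d}$. By Lemma \ref{lem-smooth}(a),
$$[T_{V_d}]-[T_M]=[T_{B_d}]+[R\Gamma(E\otimes L^{-1})].$$
On the other hand,
$$[T_\cA]-[Q]-[P]=[T_{B_d}]+[\mathrm H^0(E\otimes L^{-1}(n\Sigma))]-[Q],$$
which is the same class.
\end{proof}

\subsubsection{} Let $\cA'\subset\cA$ be the zero scheme of the image of $\mathsf s$ in $Q''$. It is the locus where $H$ has no poles. Put $m=\op{rk}P+nl$.

\begin{lem}\label{lem-dimension}
The space $\cA'$ has pure dimension $m$.
\end{lem}
\begin{proof}
It is cut out by $nl$ equations, so each component has dimension at least $m$. Consider the stratum where the zero divisor $D'$ of $v$ has total degree $e$, and put $L^-=L(-D')$. We count its parameters as a stack.
\begin{itemize}
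\item The divisor $D'$ gives $e$.
\item The line bundle $L$ and the section $H$ of $F^*L^-\otimes L^{-1}$ give at most $(p-1)|d|-pe$. Indeed, this is the degree of the divisor of that section. The divisor determines $L$ up to finitely many choices, by Lemma \ref{lem-hasse}(b). The $f$ scalars in $H$ cancel against $\op{Aut}(L)$.
\item The extension $E'$ of $L^-$ by its inverse gives $2(|d|-e)+\gamma$.
\item The section $\theta$ gives $\op{rk}P$.
\item The lifts $u$ of $H$ form a torsor under $\mathrm H^0((F^*L^-)^{-1}\otimes L^{-1}(n\Sigma))$. As $n\gg0$, this gives $nl-p(|d|-e)-|d|-\gamma$.
\end{itemize}
The sum is $m-e$.
\end{proof}

\subsubsection{} The last ingredient is a special case of \cite{FL}. We include its short proof.

\begin{lem}\label{lem-cone}
Let $T$ be proper over $k$, let $j$ be a morphism from $T$ to a projective space, and put $\lambda=j^*\cO(1)$. Let $C\subset\lambda^{\oplus m}$ be an integral closed cone of dimension $m$. Its intersection with the zero section has degree $\ge0$. If $j$ is finite, the degree is positive.
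\end{lem}
\begin{proof}
If $C$ lies in the zero section, the degree is $c_1(\lambda)^m\cdot[C]$, and both claims are clear. Otherwise $\mathbb P(C)\subset T\times\mathbb P^{m-1}$ has dimension $m-1$. The degree is then the integral over $\mathbb P(C)$ of the top Chern class of the universal quotient of $\lambda^{\oplus m}$. With $h$ the hyperplane class of $\mathbb P^{m-1}$, it equals
$$\sum_{i=0}^{m-1}c_1(\lambda)^ih^{m-1-i}\cdot[\mathbb P(C)].$$
Every term is nonnegative. If $j$ is finite, then $c_1(\lambda)+h$ is ample. Expanding its top power shows that some term is positive.
\end{proof}

\subsubsection{} We can now conclude. By Lemma \ref{lem-dimension}, the section of $Q''$ defining $\cA'$ in the smooth space $\cA$ is regular. On $\cA'$, the section $\mathsf s$ takes values in $Q'\oplus P$, which has rank $m$. By Lemma \ref{lem-second} and the functoriality of Gysin maps \cite[Theorem 6.5]{Fu}, $I_d(a)$ is the degree of the intersection of the zero section with the normal cone
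$$C_{Z_{a,d}/\cA'}\subset(Q'\oplus P)|_{Z_{a,d}}.$$

This cone has pure dimension $m$. Its cycle is a sum, with positive coefficients, of integral cones, each lying over some $T$ as in \S\ref{sec-lambda}. By \eqref{eq-nu}, both $Q'|_T$ and $P|_T$ are constant vector spaces tensored with $\nu^{-2}$. Hence
$$(Q'\oplus P)|_T\cong\lambda^{\oplus m}.$$
Lemma \ref{lem-cone} gives $I_d(a)\ge0$. If $d$ is the degree of a minimal pair, Lemma \ref{lem-minimal} shows that the cone is nonempty and $j$ is finite, so $I_d(a)>0$. This proves Proposition \ref{prop-positive}, and with it Theorem \ref{thm-main}. \qed

\begin{rem}
The hypothesis that $a$ is not exceptional was used only to choose $\Sigma$. It can also be dropped when $Z_{a,k}$ has an isolated point. At such a point, $Z_a$ is cut out by $r$ equations in a local ring of dimension $r+1$, and its special fiber is Artinian. So $p$ is not nilpotent there, and Proposition \ref{prop-points} gives a cusp form.
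\end{rem}

\end{document}
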